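\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\f}{\varphi}
\newcommand{\dbar}{\bar\partial}
\numberwithin{equation}{section}

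\begin{document}

\title[Second variation of the K-energy]{Second variation of the K-energy and branching of Monge-Amp\`ere leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32W20, 32U05, 32U40, 32Q15}
\keywords{K\"ahler manifold, weak geodesic, K-energy, Monge-Amp\`ere foliation, Bergman kernel}

\begin{abstract}
We compute the second derivative of the K-energy along the weak geodesic between any two K\"ahler potentials. It is the sum of Mabuchi's classical integral and of a positive measure which counts the branch points of the Monge-Amp\`ere leaves, as in the Riemann-Hurwitz formula. The second term can be non-zero. The formula holds for all $C^{1,1}$ solutions of the homogeneous Monge-Amp\`ere equation over a plane domain, in every dimension and every K\"ahler class, with no non-degeneracy assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

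Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$ and volume one. We write $dd^c=\frac{i}{2\pi}\partial\dbar$ and $\omega_u=\omega+dd^cu$, and we let $\cH$ be the space of K\"ahler potentials. The variational study of constant scalar curvature metrics starts from a computation of Mabuchi \cite{Mab87}: along a smooth geodesic of $\cH$ the K-energy satisfies
\begin{equation}\label{eq:mab}
\frac{d^2}{dt^2}\cM(u_t)=\int_X|\dbar\nabla^{1,0}\dot u_t|^2_{\omega_{u_t}}\,\omega_{u_t}^n .
\end{equation}
Two points of $\cH$ are in general joined only by a weak geodesic. It is of class $C^{1,1}$ \cite{Chen00,CTW17}, it need not be $C^2$ \cite{LV13,DL12}, and the forms $\omega_{u_t}$ may degenerate \cite{XY26,GS26}.

The first order identity for the speed of a geodesic survives this loss of regularity. This is due to Chen \cite{Chen00} and Darvas \cite{Dar15}, and Di Nezza and Lu \cite{DNL21} extended it to finite entropy potentials in big and nef classes. Of the second order identity \eqref{eq:mab}, what is known to survive is the sign. Berman and Berndtsson \cite{BB17} proved that $\cM$ is convex along weak geodesics; see \cite{CLP16} for another proof and \cite{BDL17,DNL21} for extensions. We address the following

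\begin{quest}
What is the positive measure $\frac{d^2}{dt^2}\cM(u_t)$ along a weak geodesic?
\end{quest}

We work with complex time. Let $D\subset\bC$ be a domain, $Y=D\times X$, and let $U\in C^{1,1}_{\rm loc}(Y)$ solve
\begin{equation}\label{eq:hcma}
\Theta:=\omega+dd^cU\geq0,\qquad \Theta^{n+1}=0 .
\end{equation}
Geodesics correspond to $D=\{0<\re t<1\}$ and $U$ independent of $\im t$. Put $u_t=U(t,\cdot)$, $\mu_t=\omega_{u_t}^n$, $dA=dd^c|t|^2$, and let $m=\mu_t\otimes dA$. At $m$-almost every point the kernel of $\Theta$ is spanned by a vector $V=\partial_t+b$ with $b$ tangent to $X$. For a geodesic, $b=-\frac12\nabla^{1,0}\dot u_t$.

A \emph{plaque} is a holomorphic map $\zeta$ from a subdomain of $D$ to $X$ such that the local potentials of $\Theta$ are harmonic on its graph. A \emph{leaf} is the Riemann surface obtained by continuing a germ of plaque in all possible ways. A leaf need not be a graph over $D$, because the continuation may run into a \emph{branch point}. The order $e\in\{2,3,\dots,\infty\}$ of a branch point is the number of turns around it after which the germ comes back to itself. For a point on a leaf we let $d$ be the radius of the largest disc over which its germ extends as a plaque, and $e$ the order of the nearest branch point. These notions are made precise in Section \ref{sec:branch}.

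\begin{theorem}\label{thm:main}
Let $U\in C^{1,1}_{\rm loc}(D\times X)$ solve \eqref{eq:hcma}. Then $m$-almost every point lies on a unique leaf, the vector field $b$ is approximately differentiable along $X$ at $m$-almost every point, and the limit
\[
\cB:=\lim_{r\to0}\ \frac1{r^2}\;t_*\Big({\bf 1}_{\{d<r\}}\big(1-\tfrac1e\big)\,m\Big)
\]
exists as a Radon measure on $D$. We have
\begin{equation}\label{eq:main}
dd^c\cM(u_t)=\Big(\int_X|\dbar b|^2_{\omega_{u_t}}\,\omega_{u_t}^n\Big)dA+\cB .
\end{equation}
In particular, along the weak geodesic joining $u_0,u_1\in\cH$,
\begin{equation}\label{eq:maingeo}
\frac{d^2}{dt^2}\cM(u_t)=\int_X|\dbar\nabla^{1,0}\dot u_t|^2_{\omega_{u_t}}\,\omega_{u_t}^n+4\pi\,\mathfrak b
\end{equation}
in the sense of distributions on $(0,1)$, where $\mathfrak b(I)=\cB(I+i[0,1])$.
\end{theorem}

The $r$-neighborhood of a branch point of finite order $e$ has $dA$-area $er^2$. Thus $\cB$ is the average over the leaves of the ramification divisor of $t$, in which such a point has multiplicity $e-1$. This term has no counterpart in \eqref{eq:mab}, and it does occur for endpoints in $\cH$ (Example \ref{ex}).

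Here are some consequences. The first is an upper bound for the second derivative in which only the dimension appears.

\begin{corollary}\label{cor:main}
Let $(u_t)$ be the weak geodesic joining $u_0,u_1\in\cH$.
\begin{enumerate}
\item If $\mathfrak b=0$, which is the case when $\omega_{u_t}^n\geq c\,\omega^n$ for some $c>0$, then $\cM(u_t)$ is real analytic on $(0,1)$ and
\[
0\leq\frac{d^2}{dt^2}\cM(u_t)\leq\frac{n\pi^2}{\sin^2\pi t}.
\]
\item If the integral in \eqref{eq:maingeo} vanishes on some interval, it vanishes for almost all $t$.
\item If $\cM(u_t)$ is affine on $[0,1]$, the geodesic is generated by a holomorphic vector field.
\end{enumerate}
\end{corollary}

The last statement is the strict convexity discussed in \cite[Section 1]{BB17}. It fails for general finite energy endpoints \cite{Ber19}.

For smooth non-degenerate solutions the leaves go back to Bedford and Kalka \cite{BK77}, and the density $|\dbar b|^2$ to Bedford and Burns \cite{BeBu79}. Donaldson \cite{Don02} and Chen and Tian \cite{CT08} proposed to study the K-energy through this foliation, but Ross and Witt Nystr\"om \cite{RWN15} showed that the partial regularity claimed in \cite{CT08} does not hold as stated. Dujardin \cite{Duj10} constructed solutions which are $C^{1,\alpha}$ for all $\alpha<1$ and have no disc in the support of their current. Yang and You \cite{YY26} recently obtained foliations for $C^2$ solutions. The method of \cite{BB17} avoids leaves altogether. We use its local Bergman kernels to construct them.

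The proof has three parts. In Sections \ref{sec:jensen} and \ref{sec:leaves} we show that the mass of $dd^c\cM$ on a rectangle bounds the proportion of points which do not lie on a plaque over that rectangle. In Section \ref{sec:jacobi} we construct Jacobi fields, and we deduce that the fibrewise Hessian is real analytic and non-degenerate along almost every plaque. In Sections \ref{sec:branch} and \ref{sec:formula} we compute the contribution of the branch points.

We use the $C^{1,1}$ bound throughout, and we do not prove \eqref{eq:maingeo} for general finite entropy geodesics. We do not know whether branch points of infinite order can occur on a set of leaves of positive measure; the theorem covers this possibility.

\section{Preliminaries}\label{sec:prelim}

Theorem \ref{thm:main} is local in $t$. Until Section \ref{sec:appl} we therefore assume that $D$ is bounded and that $U$ is a $C^{1,1}$ solution near $\bar D\times X$. Rectangles have sides parallel to the axes and closure in $D$.

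\subsection{The Monge-Amp\`ere current}
Fix a finite cover of $X$ by coordinate balls $B$, each relatively compact in a larger one. On $D\times B$ we write $\Theta=dd^c\f$ and
\[
g=(\f_{z_i\bar z_j}),\qquad \rho=\det g,\qquad \psi=\log\rho .
\]
We also use the global function $\Psi=\log(\mu_t/\omega^n)-C$, with $C$ such that $\Psi\leq0$. Note that $e^{-\Psi}\in L^1(m)$.

The closed positive current $T=\Theta^n$ has bounded coefficients, the cofactors of the complex Hessian of $\f$, and $m=T\wedge dA$. On $\{\rho>0\}$ we have $\alpha\wedge T=\alpha(V,\bar V)\,m$ for every $(1,1)$-form $\alpha$, with the convention
\[
dd^c\phi\,(V,\bar V)=L\phi:=\sum\phi_{i\bar j}V^i\bar V^j .
\]
Moreover $|b|^2\rho\leq C$, where $|b|$ is the norm with respect to $\omega$.

\subsection{Bergman kernels}
For $f$ holomorphic on $B$ let $\|f\|_t^2=\pi^{-n}\int_B|f|^2e^{-k\f(t,\cdot)}$. Let $K_k(t,z)$ be the Bergman kernel of this norm on the diagonal, and set
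\[
\rho_k=k^{-n}K_ke^{-k\f},\qquad\psi_k=\log\rho_k .
\]
The function $\log K_k$ is psh in $(t,z)$ \cite{Bern06}. By \cite[Theorem 2.1, Corollary 2.2]{BB17}, the $\rho_k$ are locally uniformly bounded and converge to $\rho$ in $L^1_{\rm loc}$. The same holds with $B$ replaced by any rational ball $B'\subset B$. We let $k\to\infty$ along a subsequence for which all these limits hold Lebesgue almost everywhere. A point is \emph{regular} if $\rho>0$ there and all the limits hold at that point. The regular points have full $m$-measure.

Let $e_z$ be the unit vector with $|\langle f,e_z\rangle_t|^2=|f(z)|^2/K_k(t,z)$ for all $f$.

\begin{lemma}\label{lem:orth}
If $(t,z)\neq(t,z')$ are regular, then $\langle e_z,e_{z'}\rangle_t\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $B'\ni z$ be a rational ball with kernel $K_k'$. Since $|e_z(z)|^2=K_k(t,z)$, the part of $\|e_z\|_t^2$ carried by $B'$ is at least $K_k(t,z)/K_k'(t,z)$, which tends to $1$. Hence $e_z$ and $e_{z'}$ concentrate on disjoint balls.
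\end{proof}

We need the sharp Ohsawa-Takegoshi theorem in the following form.

\begin{lemma}\label{lem:ext}
Let $\gamma$ be a radial probability density on $(\bC,dA)$ with $-\log\gamma$ subharmonic, and let $D_0\Subset D$ be a disc centered at $t_0$. Every $f_0$ with $\|f_0\|_{t_0}=1$ extends to a holomorphic function $f$ on $D_0\times B$ with $\int_{D_0}\|f\|_t^2\,\gamma(t-t_0)\,dA\leq1$.
\end{lemma}

\begin{proof}
We follow Berndtsson and Lempert \cite{BL16}. Take $t_0=0$ and consider the weights $k\f(\lambda t,z)-\log\gamma(t)$, which are psh in $(\lambda,t,z)$. Let $\xi$ be a compactly supported measure on $\{0\}\times B$, seen as a functional on the corresponding Bergman spaces of $D_0\times B$. The logarithm of its norm is subharmonic in $\lambda$ by Berndtsson's theorem, and radial, so it increases with $|\lambda|$. At $\lambda=0$ this norm is at least the norm of $\xi$ dual to $\|\cdot\|_0$. The same is then true at $\lambda=1$, and the lemma follows by duality.
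\end{proof}

\subsection{The K-energy}
The K-energy is given by the Chen-Tian formula
\[
\cM(u)=\bar S\,E(u)-nE_{\Ric(\omega)}(u)+\Ent(\omega^n,\omega_u^n),
\]
with the notation of \cite{DNL21}. The energy terms satisfy $dd^cE(u_t)=0$ and $dd^c\,nE_{\Ric(\omega)}(u_t)=t_*(\Ric(\omega)\wedge T)$, see \cite{BB17}. The next lemma refines the positivity argument of that paper.

\begin{lemma}\label{lem:pos}
{\rm (i)} The function $\Psi$ is integrable for the trace measure of $T$. In particular $T$ is carried by $\{\rho>0\}$, and $(1+|b|^2)\log(2+|b|^2)\in L^1(m)$.

{\rm (ii)} Let $w\geq0$ be bounded with compact support in $D\times B$, and assume that $dd^c(wT)=Fm$ with $|F|\leq C(1+|b|^2)$. Then $\int\f F\,dm=0$, $\int\psi F\,dm\geq0$, and $\int vF\,dm\geq0$ for every bounded psh function $v$ near ${\rm supp}\,w$.
\end{lemma}

\begin{proof}
(i) Let $\Psi_A=\max(\Psi,-A)$. Replacing $\psi$ by $\psi_k$, we write $\Psi_A$ locally as a bounded almost everywhere limit of functions $v_k-k\f$, where $v_k$ is bounded and $C\omega$-psh with $C$ independent of $A$ and $k$. As $dd^c\f\wedge T=0$, we get $dd^c(\Psi_AT)\geq-C\omega\wedge T$.

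Test this inequality with the $C^{1,1}$ function $w=\chi(t)^2(\sup U-U)$, where $\chi$ is a cut-off. Since $-dd^cU\wedge T=\omega\wedge T$ and $U$ is Lipschitz, the Cauchy-Schwarz inequality gives $dd^cw\wedge T\geq\frac12\chi^2\omega\wedge T-Cm$. Therefore
\[
\int\chi^2|\Psi_A|\,\omega\wedge T\leq C+C\int|\Psi|\,dm .
\]
Let $A\to\infty$. We may take $\chi=1$ on $\bar D$, since $U$ is a solution on a larger domain. The last assertion follows from $|b|^2\rho\leq C$.

(ii) For smooth $v$ we have $\int vF\,dm=\int w\,dd^cv\wedge T$. Regularizing gives the claim for $v$. It also gives the claim for $\f$, because the positive measures $dd^c\f_\epsilon\wedge T$ tend to $0$ when $\f_\epsilon\searrow\f$. Now $\max(\psi_k,-A)+k\f$ is bounded and psh, so $\int\max(\psi_k,-A)F\,dm\geq0$. Let $k\to\infty$, and then $A\to\infty$ using (i).
\end{proof}

Thus $\cR:=dd^c(\psi T)=dd^c(\Psi T)-\Ric(\omega)\wedge T$ is a positive measure on $Y$, and
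\begin{equation}\label{eq:sigma}
\sigma:=t_*\cR=dd^c\cM(u_t).
\end{equation}

\section{Jensen measures}\label{sec:jensen}

\subsection{The resolvent}
We use the Dirichlet form of the current $T$, as in Fukushima and Okada \cite{FO87}. Since $T$ is closed, real smooth functions $\phi,\phi'$ with $\phi$ compactly supported satisfy $\int V\phi\,dm=0$ and
\begin{equation}\label{eq:ibp}
\cE(\phi,\phi'):=\re\int V\phi\,\overline{V\phi'}\,dm=-\int\phi\,L\phi'\,dm .
\end{equation}
The first identity shows that $V$ is closable in $L^2(m)$. Let $\cF$ be the closure of $C_c^\infty(Y)$ for the norm $(\int\phi^2dm+\cE(\phi,\phi))^{1/2}$. The usual chain and truncation rules hold in $\cF$, and \eqref{eq:ibp} extends to bounded $\phi\in\cF$ when $\phi'$ is smooth on $\bar Y$.

For $0<s\leq1$ and $0\leq q\in L^1(m)$, let $G_s^q=(1-sL+sq)^{-1}$ be defined by the Lax-Milgram theorem on $\cF\cap L^2(qm)$, and let $G_s=G_s^0$. By truncation these operators are positive contractions of every $L^p(m)$ and decrease with $q$. They are symmetric and given by kernels $G_s^q(x,dy)$, and $G_sF\to F$ in $L^1(m)$ as $s\to0$. If $\phi\geq0$ is smooth on $\bar Y$, then
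\begin{equation}\label{eq:comp}
G_s^q(\phi-sL\phi+sq\phi)\leq\phi .
\end{equation}
To see this, let $v=G_s^qF$ with $F\geq0$ bounded, test the equation of $v$ with $\min(\phi,v/\epsilon)$, and let $\epsilon\to0$.

The kernel of $(1-s\partial_t\partial_{\bar t})^{-1}$ on $\bC$ is the probability density
\[
\gamma_s(t)=\frac1s\int_0^\infty e^{-a-|t|^2/(sa)}\,\frac{da}a .
\]
It decays exponentially, and $\gamma_1(t)=-\log|t|^2+O(1)$ near $0$. The integrand is log-concave in $(\log a,\log|t|)$, so $-\log\gamma_s$ is subharmonic by Pr\'ekopa's theorem.

Apply \eqref{eq:comp} to $\phi=\gamma_s*\chi$, where $\chi\geq0$ is a test function of $t$. We find that for almost every $x=(t,z)$,
\begin{equation}\label{eq:dis}
G_s(x,dt'dz')=\gamma_s(t'-t)\,dA(t')\;p^s_{t,t'}(z,dz'),
\end{equation}
where $p^s_{t,t'}(z,\cdot)$ has mass at most one and is zero for $t'\notin D$. By symmetry, $\mu_t\,p^s_{t,t'}\leq\mu_{t'}$ for almost all $(t,t')$.

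If $\phi\in C^\infty(X,\bR)$ and $c\in C(\bar Y,\bC)$, then
\begin{equation}\label{eq:mom}
\limsup_{s\to0}\frac1s\iint\big|\phi(z')-\phi(z)-2\re c(x)(t'-t)\big|^2G_s(x,dy)\,dm(x)\leq2\int|V\phi-c|^2dm,
\end{equation}
where $y=(t',z')$. Indeed, call the integrand $\Gamma_x(y)$. It is a combination of finitely many smooth functions of $y$ with coefficients bounded in $x$. By \eqref{eq:comp} we have $G_s\Gamma_x(x)\leq s\,G_s(L\Gamma_x)(x)$, and $G_s(L\Gamma_x)(x)$ tends in $L^1(m)$ to $L\Gamma_x(x)=2|V\phi-c|^2(x)$.

\subsection{Localization in a chart}
Call an open set $O$ \emph{small} if $O\Subset\Delta\times B$ for a disc $\Delta$ with $4\Delta\subset D$.

\begin{prop}\label{prop:jensen}
Let $K$ be a compact subset of a small open set $O$. For each $s$ and almost every $x\in K$ there is a probability measure $\nu_x=h\,\nu_x^0$, compactly supported in $O$, with $h\geq1$ and $\nu^0_x\leq G_s(x,\cdot)$, such that:
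\begin{enumerate}
\item $\int\f\,d\nu_x=\f(x)$, and $v(x)\leq\int v\,d\nu_x$ for all $v$ psh near $\bar O$;
\item the functions
\[
\Xi_s(x)=\int\psi\,d\nu_x-\psi(x),\qquad\varepsilon_s(x)=\int(h\log h+h-1)\,d\nu_x^0
\]
are non-negative, $\int_K\Xi_s\,dm\leq s\,\cR(O)$, and $\int_K\varepsilon_s\,dm=o(s)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\xi\in C_c^\infty(O,[0,1])$ equal to $1$ near $K$. Set $\xi_j=\xi+1/j$ and
\[
q_j=C_0(1+|b|^2)\,\xi_j^{-2}\,{\bf 1}_{\{\xi<1\}},
\]
with $C_0$ so large that $L(\xi_j^4)\leq q_j\xi_j^4$. Let $q=\lim q_j$, let $G^q_s$ be the decreasing limit of the $G_s^{q_j}$, and put $\nu_x^0=G_s^q(x,\cdot)$ and $h=1+sq$.

Let $0\leq F\leq{\bf 1}_K$. By \eqref{eq:comp}, $w_j=G_s^{q_j}F\leq\xi_j^4$, so $q_jw_j\leq C_0(1+|b|^2)\xi_j^2$. By dominated convergence the limit $w=G_s^qF$ satisfies
\[
0\leq w\leq\xi^4,\qquad s\,dd^c(wT)=(hw-F)\,m,
\]
where $hw=0$ on $\{\xi=0\}$. By symmetry $\int F(x)\,\nu_x\,dm(x)=hw\,m$. Apply Lemma \ref{lem:pos} (ii) for all such $F$, using $v=\pm1$ and a countable dense family of continuous psh functions. This shows that $\nu_x$ is a probability measure, that (1) holds, and that $\Xi_s\geq0$.

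Now take $F={\bf 1}_K$. Lemma \ref{lem:pos} (ii) applied to $\xi^4-w$ gives $\int_K\Xi_s\,dm\leq s\int\xi^4d\cR$. Finally,
\[
\frac1s\int_K\varepsilon_s\,dm\leq\int w\,q\,\big(2+\log(1+q)\big)\,dm .
\]
As $w\leq\xi^4$, Lemma \ref{lem:pos} (i) provides an integrable majorant independent of $s$. The integrand tends to $0$ in measure, because $q=0$ on $K$ and $w\leq G_s{\bf 1}_K\to{\bf 1}_K$.
\end{proof}

For almost every $x$ the measures $\nu_x$ and $G_s(x,\cdot)$ are carried by regular points. By Fatou's lemma, $\limsup_k\int\psi_k\,d\nu_x\leq\psi(x)+\Xi_s(x)$.

Let $f$ be holomorphic on $D_0\times B\supset\bar O$, with $0<\|f\|_t<\infty$ for almost all $t$, and set $c_k=|f|^2/(K_k\|f\|^2_t)\leq1$. Property (1) gives
\begin{equation}\label{eq:J1}
\log\big(k^{-n}|f|^2e^{-k\f}\big)(x)\leq\int\big(\psi_k+\log\|f\|^2_t+\log c_k\big)\,d\nu_x .
\end{equation}
For any function $F\geq0$ of $t$, Jensen's inequality applied to $F/h$ and \eqref{eq:dis} give
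\begin{equation}\label{eq:J2}
\int\log F\,d\nu_x\leq\int h\log h\,d\nu^0_x+\log\int F(t)\,\gamma_s(t-t(x))\,dA .
\end{equation}

We shall twice use the following covering. Given a closed rectangle $Q$ and $\delta>0$, there are finitely many compact sets $K_i$, contained in small open sets $O_i$, such that
\begin{equation}\label{eq:cover}
Q\times X\subset\bigcup K_i^\circ,\qquad\sum\cR(O_i)\leq\sigma(Q)+\delta .
\end{equation}
It is obtained by thickening a fine partition of $Q\times X$ whose pieces have $\cR$-null relative boundaries.

\subsection{The kernels are almost Dirac masses}
Let $\Phi^s_{t,t'}(z)$ be a measurable choice of an atom of largest mass of $p^s_{t,t'}(z,\cdot)$, or any point if there is no atom. For $x=(t,z)$ put
\[
N_s(x)=1-G_s\big(x,\{(t',z'):z'=\Phi^s_{t,t'}(z)\}\big).
\]

\begin{prop}\label{prop:dirac}
For every closed rectangle $Q$,
\[
\limsup_{s\to0}\frac1s\int_{Q\times X}N_s\,dm\leq2\,\sigma(Q).
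\]
\end{prop}

\begin{proof}
By \eqref{eq:cover} it is enough to prove that $N_s\leq2(\Xi_s+\varepsilon_s)$ almost everywhere on $K$. Let $x=(t,z)$ be regular, and let $f$ be the extension of $e_z$ given by Lemma \ref{lem:ext} with $\gamma=\gamma_s$. The left-hand side of \eqref{eq:J1} is $\psi_k(x)$. Since $1-c_k\leq-\log c_k$, \eqref{eq:J1} and \eqref{eq:J2} yield
\[
\limsup_k\int(1-c_k)\,d\nu^0_x\leq\Xi_s(x)+\int h\log h\,d\nu_x^0 .
\]
The mass of $\nu_x^0$ is $1-\int(h-1)\,d\nu^0_x$, so $\liminf_k\int c_k\,d\nu_x^0\geq1-\Xi_s(x)-\varepsilon_s(x)$.

Let $p=p^s_{t,t'}(z,\cdot)$ and let $p_{\max}$ be the mass of its largest atom. On the fibre over $t'$ we have $c_k(z')=|\langle\hat f,e_{z'}\rangle|^2$ for a unit vector $\hat f$. Bounding the norm of the operator $\int_Be_{z'}\otimes e_{z'}^*\,dp$ by its Hilbert-Schmidt norm, we get
\[
\int_Bc_k\,dp\leq\Big(\iint_{B\times B}|\langle e_{z'},e_{z''}\rangle|^2\,dp\,dp\Big)^{1/2}.
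\]
By Lemma \ref{lem:orth} the limit of the right-hand side is at most $\sqrt{p_{\max}}\leq1-\frac12(1-p_{\max})$. Integrating in $t'$ gives $\limsup_k\int c_k\,d\nu_x^0\leq1-\frac12N_s(x)$.
\end{proof}

\section{Existence and uniqueness of leaves}\label{sec:leaves}

\subsection{Plaques over a rectangle}
The next estimate has the form of the bounds on bad components in the theory of laminar currents \cite{BLS93,dT04}, with the K-energy in place of the genus.

\begin{prop}\label{prop:plaques}
For every open rectangle $Q$ there is a measure $\lambda$ on plaques $\zeta:Q\to X$, of mass at least $1-C\sigma(\bar Q)$, whose image under $\zeta\mapsto\zeta(t)$ is at most $\mu_t$ for every $t\in Q$. Here $C$ is an absolute constant. For $\lambda$-almost every $\zeta$ we have $\zeta'(t)=b(t,\zeta(t))$ almost everywhere.
\end{prop}

\begin{proof}
{\bf Step 1: discrete plaques.} Cut $Q$ into congruent cells with sides between $r$ and $2r$. Index them by $v\in\bZ_{\geq0}^2$, and let ${\bf i},{\bf j}$ be the unit vectors. Put $s=r^2$, $p=p^s$, $\Phi=\Phi^{2s}$ and $N=N_{2s}$. The identity $G_{2s}=\sum_{l\geq1}2^{-l}(G_s)^l$ shows that the graph $\Gamma$ of $t'\mapsto\Phi_{t,t'}(z)$ satisfies
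\begin{equation}\label{eq:two}
1-G_s(x,\Gamma)\leq2N(x),\qquad1-(G_s)^2(x,\Gamma)\leq4N(x).
\end{equation}

We form a tree rooted at $0$. The parent of $v$ is $v-{\bf j}$, or $v-{\bf i}$ if $v$ is in the bottom row. Whenever the cells exist, we give $v$ an extra child $v^*$ placed in the cell $v+{\bf i}$, and we give $v^*$ a child $v^{**}$ placed in the cell $v+{\bf i}+{\bf j}$.

Choose independent uniform points $t_v$ in the cells. Draw $z_0$ with law $\mu_{t_0}$. If a node over $t$ carries the point $z$, draw the point of each child over $t'$ with law $p_{t,t'}(z,\cdot)$; with the remaining probability the child and its descendants carry no point. Given the $t_v$, the law of the point of a node over $t$ is at most $\mu_t$.

A node carrying $z$ over $t$ is \emph{faulty} if one of its children or grandchildren, say over $t'$, does not carry $\Phi_{t,t'}(z)$. We have $\gamma_s\geq c/r^2$ between adjacent cells. By \eqref{eq:two}, a node is therefore faulty with probability at most $Cr^{-2}\int_{{\rm cell}\times X}N\,dm$. By Proposition \ref{prop:dirac}, the event $\Omega$ that no node is faulty has probability at least $1-C\sigma(\bar Q)-o(1)$.

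On $\Omega$ we have $z_{v^*}=z_{v+{\bf i}}$ for all $v$. In the bottom row this holds because both nodes are children of $v$. If it holds for $v$, applying $\Phi$ gives $z_{v^{**}}=z_{v+{\bf i}+{\bf j}}$. The nodes $v^{**}$ and $(v+{\bf j})^*$ are grandchildren of $v$ in the same cell, so they carry the same point. This proves the claim for $v+{\bf j}$.

\medskip
{\bf Step 2: the limit.} By Step 1, on $\Omega$ every increment between adjacent cells $v,v'$ is an increment along an edge of the tree. Hence \eqref{eq:mom} gives
\begin{equation}\label{eq:disc}
\limsup_{r\to0}\mathbb E\Big[{\bf 1}_\Omega\sum_{v,v'}\big|\phi(z_{v'})-\phi(z_v)-2\re c(t_v,z_v)(t_{v'}-t_v)\big|^2\Big]\leq C\|V\phi-c\|^2_{L^2(m)},
\end{equation}
where $v'=v+{\bf i}$ or $v+{\bf j}$. Embed $X$ in a Euclidean space and let $\zeta_r:Q\to X$ be equal to $z_v$ on the cell $v$. Taking $c=0$, we see that the discrete Dirichlet energy of $\zeta_r$ has bounded mean on $\Omega$. The laws of $\zeta_r$ restricted to $\Omega$ are thus tight in $L^2(Q)$. A limit $\lambda$ is carried by $W^{1,2}(Q,X)$, has the required mass, and satisfies
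\begin{equation}\label{eq:dom}
\iint_QF(t,\zeta(t))\,dA\,d\lambda\leq\int F\,dm\qquad\text{for all }F\geq0 .
\end{equation}

The offsets of the $t_v$ from the centers of the cells, divided by $r$, are bounded. Their differences between adjacent cells therefore tend weakly to $0$, as step functions on $Q$. By lower semicontinuity \eqref{eq:disc} becomes
\[
\int\|\partial_t(\phi\circ\zeta)-c(t,\zeta)\|^2_{L^2(Q)}\,d\lambda\leq C\|V\phi-c\|^2_{L^2(m)} .
\]
Let $c\to V\phi$ and use \eqref{eq:dom}. We get $\partial_t(\phi\circ\zeta)=(V\phi)(t,\zeta)$. So the differential of $\zeta$ is almost everywhere complex linear, and $\zeta'=b$.

Such a map is weakly harmonic. Indeed its energy is a multiple of $\int\zeta^*\omega$, which is invariant under compactly supported variations and bounds the energy from below. By H\'elein's theorem \cite{Hel91}, $\zeta$ is smooth, hence holomorphic.

By \eqref{eq:dom}, the $\lambda$-average of the currents of integration on the graphs is at most $T$. As $dd^c\f_\epsilon\wedge T\to0$, almost every $\zeta$ is a plaque. Finally \eqref{eq:dom} gives the bound by $\mu_t$ for almost every $t$, and then for every $t$ by weak continuity.
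\end{proof}

\subsection{Uniqueness}
Let $\zeta$ be a plaque with values in $B$, and put $P(t)=\partial_z\f(t,\zeta(t))$. For holomorphic $v$, the function $\f(t,\zeta+\epsilon v)-\f(t,\zeta)$ is subharmonic. Dividing by $\epsilon\to0^\pm$ shows that $\re(P\cdot v)$ is harmonic for all $v$. Hence $P$ is holomorphic, as in the smooth theory \cite{Sem92,Don02}. The functions
\begin{equation}\label{eq:resc}
\f^\epsilon(t,w)=\epsilon^{-2}\big(\f(t,\zeta+\epsilon w)-\f(t,\zeta)-2\epsilon\,\re P\cdot w\big)
\end{equation}
are therefore psh in $(t,w)$. They are uniformly $C^{1,1}$ in $w$, and $|\f^\epsilon|\leq C|w|^2$. If $\partial_z\f(t,\cdot)$ is differentiable at $\zeta(t)$, then $\f^\epsilon(t,\cdot)$ converges to a quadratic form
\[
H_t(w)=\sum g_{i\bar j}w^i\bar w^j+\re\sum S_{ij}w^iw^j .
\]

\begin{lemma}\label{lem:unique}
If $\partial_z\f(t_0,\cdot)$ is differentiable at $z_0$ and $g(t_0,z_0)>0$, then at most one germ of plaque passes through $(t_0,z_0)$.
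\end{lemma}

\begin{proof}
Suppose that $\zeta$ and $\zeta+(t-t_0)^lv(t)$ are two such germs, with $l\geq1$ and $v_0=v(t_0)\neq0$. Let $F_r(\tau,w)=\f^{r^l}(t_0+r\tau,w)$. A subsequence converges as $r\to0$ to a psh function $F$ on $\bC\times\bC^n$ with $|F|\leq C|w|^2$. The convergence is in $L^1_{\rm loc}$ in $\tau$, locally uniformly in $w$. By Liouville's theorem $F$ does not depend on $\tau$, and the submean inequality at $\tau=0$ gives $F\geq H_{t_0}$.

The function $F_r(\tau,\tau^lv(t_0+r\tau))$ is harmonic and vanishes at $0$. Its mean over the unit disc is thus $0$. In the limit, the mean of $H_{t_0}(\tau^lv_0)$ is at most $0$. But this mean is a positive multiple of $g(v_0,v_0)$.
\end{proof}

\subsection{The transverse measure}\label{ss:transverse}
By Rademacher's theorem, Lemma \ref{lem:unique} applies at $\mu_t$-almost every point, for every $t$. Let $[t,t']$ be a horizontal or vertical segment of zero $\sigma$-measure; this excludes countably many lines. Apply Proposition \ref{prop:plaques} to rectangles shrinking to the segment. We find that $\mu_t$-almost every point lies on a unique germ of plaque, that this germ continues along the segment, and that the continuation carries $\mu_t$ to $\mu_{t'}$.

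Consequently, if $\Delta$ is a disc or a rectangle, the formula
\[
\lambda_\Delta(\cP)=\mu_t\{\zeta(t):\zeta\in\cP\}
\]
defines a measure on the plaques over $\Delta$ which is the same for almost all $t\in\Delta$. The restriction of $m$ to the union of their graphs is the image of $\lambda_\Delta\otimes dA$. For a rectangle,
\begin{equation}\label{eq:defect}
\|\lambda_Q\|\geq1-C\sigma(\bar Q).
\end{equation}

Leaves are the connected components of the space of germs of plaques, and $t$ is a local coordinate on them. Any two germs of a leaf are joined by a chain of rational discs. Hence the leaves which contain a plaque from a given $\lambda_\Delta$-null set form an $m$-null set, and we can speak of \emph{almost every leaf}. Likewise, an injective measurable map which moves points inside their leaves, and is piecewise affine in $t$ with Jacobian $J$, multiplies $m$ by $J$. On almost every leaf, $V$ and $L$ act as $\partial_t$ and $\partial_t\partial_{\bar t}$.

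\section{Jacobi fields}\label{sec:jacobi}

For almost every plaque $\zeta:\Delta\to B$ over a disc, the form $H_t$ exists and $g_t=g(t,\zeta(t))>0$ for almost every $t$. Moreover $\log\det g_t$ agrees almost everywhere with a subharmonic function, being the limit of the subharmonic functions $\psi_k(t,\zeta(t))$, which are locally uniformly bounded above. We fix such a plaque.

The key point is that nearby plaques separate from $\zeta$ at a bounded rate. The proof is based on the second difference argument of Bedford and Taylor \cite{BT76}.

\begin{lemma}\label{lem:doubling}
Let $\zeta_j\neq\zeta$ be plaques converging to $\zeta$ locally uniformly on $\Delta$. If $\Delta_1\Subset\Delta_2\Subset\Delta$ are concentric discs, then $\sup_{\Delta_2}|\zeta_j-\zeta|\leq C\sup_{\Delta_1}|\zeta_j-\zeta|$ with $C$ independent of $j$.
\end{lemma}

\begin{proof}
Fix a concentric disc $\Delta_3$ with $\Delta_2\Subset\Delta_3\Subset\Delta$, and write $y_j=\zeta_j-\zeta$. Let $\eta,\eta_0$ be radial mollifiers on $\bC^n$, with $\eta>0$ on $\{|w|\leq3\}$ and $\eta_0$ supported in the unit ball. Let $\bar g_\epsilon(t)$ be the $\eta_0$-average of the complex Hessian of $\f^\epsilon(t,\cdot)$.

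We have $0\leq\f^\epsilon*\eta-\f^\epsilon\leq C$, the convolution being in $w$. Along the curves $w=0$ and $w=y_j/\epsilon$ the function $\f^\epsilon$ is harmonic. Hence the mass of $dd^c(\f^\epsilon*\eta)$ on each of these curves over $\Delta_3$ is at most $C$.

Where $|y_j|\leq2\epsilon$, the densities of these two masses dominate the $\eta_0$-average of the full complex Hessian of $\f^\epsilon$, evaluated on $(1,0)$ and on $(1,y_j'/\epsilon)$ respectively. This average is a semipositive form. Taking the difference of the two vectors, we obtain
\begin{equation}\label{eq:energy}
\int_{\Delta_3\cap\{|y_j|\leq2\epsilon\}}\bar g_\epsilon(y_j',y_j')\,dA\leq C\epsilon^2 .
\end{equation}

The entries of $\bar g_\epsilon$ are integrals of $\f^\epsilon$ against second derivatives of $\eta_0$. They are thus linear combinations of uniformly bounded subharmonic functions of $t$, and are bounded in $W^{1,2}(\Delta_3)$. They converge boundedly almost everywhere to the entries of $g_t$.

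Consider a family of paths $\Gamma_\theta\subset\Delta_3$, $0\leq\theta\leq1$, each made of a circle surrounding $\Delta_2$ and of a radial segment joining it to $\partial\Delta_1$. We let the radius and the angle vary linearly with $\theta$. Subharmonic functions belong to $W^{1,1}_{\rm loc}$, so there is $c>0$ such that $g_t\geq2c$ on $\Gamma_\theta$ for a set of $\theta$ of measure at least $3/4$. The one-dimensional inequality $\|F\|_\infty^2\leq C\|F\|_{L^2}\|F\|_{W^{1,2}}$ shows that $\sup_{\Gamma_\theta}|\bar g_\epsilon-g|\to0$ in measure as $\epsilon\to0$.

Fix an integer $N$ and let $\epsilon_i=2^i\sup_{\Delta_1}|y_j|$. For large $j$, \eqref{eq:energy} lets us choose a path $\Gamma_\theta$ on which $\bar g_{\epsilon_i}\geq c$ for all $i<N$, and
\[
\sum_{i<N}\epsilon_i^{-2}\int_{\Gamma_\theta\cap\{|y_j|\leq2\epsilon_i\}}|y_j'|^2\,|dt|\leq CN,
\]
with $C$ independent of $N$. If $\sup_{\Delta_2}|y_j|\geq\epsilon_N$, then by the maximum principle $|y_j|$ takes all values between $\epsilon_0$ and $\epsilon_N$ on $\Gamma_\theta$. The Cauchy-Schwarz inequality then gives $N\log2\leq C\sqrt N$, which is false for large $N$.
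\end{proof}

A \emph{Jacobi field} along $\zeta$ is a holomorphic map $w:\Delta\to\bC^n$ such that
\[
\pi_i(t)=\sum_j\big(g_{i\bar j}\bar w^j+S_{ij}w^j\big)
\]
agrees almost everywhere with a holomorphic function for each $i$.

By Lemma \ref{lem:doubling}, a subsequence of $y_j/\sup_{\Delta_1}|y_j|$ converges on $\Delta$ to a holomorphic map $w\neq0$. This map is a Jacobi field. Indeed, if $P_j=\partial_z\f(t,\zeta_j)$, the holomorphic functions $(P_j-P)/\sup_{\Delta_1}|y_j|$ are locally bounded and converge almost everywhere to $\pi$.

\begin{prop}\label{prop:jacobi}
The field $b$ is approximately differentiable along $X$ at $m$-almost every point. On almost every leaf, $\psi$ agrees almost everywhere with a real analytic function, which satisfies
\begin{equation}\label{eq:BB}
L\psi=|\dbar b|^2_{\omega_{u_t}} .
\end{equation}
More precisely, given a base point on the leaf, we have in each chart
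\begin{equation}\label{eq:siegel}
\psi=-\log|\det\alpha|^2-\log\det(I-\bar ZZ).
\end{equation}
Here $\alpha$ is a holomorphic frame of the pull-back of $T_X$ to the leaf, and $Z$ is a holomorphic map from the leaf to the symmetric matrices of operator norm less than $1$, vanishing at the base point.
\end{prop}

\begin{proof}
For two Jacobi fields $w,\tilde w$, the function $\pi\cdot\tilde w-\tilde\pi\cdot w=2i\,\im g_t(\tilde w,w)$ is holomorphic and imaginary, hence constant.

Let $t_0$ be a Lebesgue point of $H_t$ with $g_{t_0}>0$. A non-zero Jacobi field does not vanish at $t_0$. Otherwise $w\sim(t-t_0)^lv$ with $l\geq1$ and $v\neq0$. The locally bounded holomorphic functions $r^{-l}\pi(t_0+r\tau)$ would then converge in measure to $\bar\tau^lg_{t_0}\bar v+\tau^lS_{t_0}v$, which is not holomorphic.

Let $\cP$ be a compact set of plaques over $\Delta$. For almost every $\zeta\in\cP$ and almost every $t_0$, the point $\zeta(t_0)$ is a Lebesgue density point of $\{\tilde\zeta(t_0):\tilde\zeta\in\cP\}$, and Lemma \ref{lem:unique} applies there. If $\zeta_j\in\cP$ and $\zeta_j(t_0)\to\zeta(t_0)$, then $\zeta_j\to\zeta$ by compactness and uniqueness. We may let $\zeta_j(t_0)$ approach from any direction. It follows that every $v\in\bC^n$ is the value at $t_0$ of exactly one Jacobi field, that this field is a limit of difference quotients taken in $\cP$, and that it has the form
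\[
J(t)v=\alpha(t)v+\beta(t)\bar v
\]
with $\alpha,\beta$ holomorphic. Since $b(t_0,\tilde\zeta(t_0))=\tilde\zeta'(t_0)$ for almost every $\tilde\zeta$, the field $b(t_0,\cdot)$ has approximate differential $J'(t_0)$ at $\zeta(t_0)$. Thus $\dbar b=\beta'(t_0)$.

Choose linear coordinates with $g_{t_0}=I$. The identity $\im g_t(Jv,J\tilde v)=\im\langle v,\tilde v\rangle$ says that, for almost every $t$,
\[
\alpha^Tg\bar\alpha-(\beta^Tg\bar\beta)^T=I\quad\text{and}\quad\alpha^Tg\bar\beta\ \text{is symmetric}.
\]
It also gives $\det g_t\cdot\det_\bR J(t)=1$. As $g$ is bounded, $J(t)$ is invertible for every $t$, and $g_t$ has a real analytic positive definite representative. The two equations show that $\alpha$ is invertible, that $Z=\alpha^{-1}\beta$ is symmetric, and that $\alpha^Tg\bar\alpha=(I-\bar ZZ)^{-1}$. This is \eqref{eq:siegel}, and the normalization can now be moved to any base point. At $t_0$ we have $Z=0$ and $Z'=\beta'$, which gives \eqref{eq:BB}.

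Jacobi fields continue along the leaf, since they are determined by their value at one point. It remains to see that they are single valued. Fix a closed chain of rational discs. Take for $\cP$ a set of plaques which continue along the chain and come back to themselves, compact for convergence on all the discs of the chain. For almost every $\zeta\in\cP$, each Jacobi field is a limit of difference quotients taken in $\cP$. By Lemma \ref{lem:doubling} these quotients converge along the whole chain, so the Jacobi field comes back to itself. There are only countably many chains.
\end{proof}

From now on, $\psi$ and $\Psi$ denote these smooth representatives on the leaves. Let a simply connected plane domain be mapped holomorphically to a leaf, and let $\varrho$ be the density of its Poincar\'e metric, normalized as $(1-|w|^2)^{-1}$ on the unit disc. The Schwarz lemma applied to $Z$ gives
\begin{equation}\label{eq:schwarz}
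0\leq\partial_w\partial_{\bar w}\psi\leq n\varrho^2 .
\end{equation}

\section{Branch points}\label{sec:branch}

\subsection{Local structure}

\begin{lemma}\label{lem:sector}
Almost every leaf has the following property. Let $\zeta$ be one of its plaques over a disc $\Delta$, and let $a\in D\cap\partial\Delta$. Then for every $N$, the map $\zeta(a+e^w)$ continues in the leaf to a sector $\{|\im w|<N,\ \re w<-c_N\}$. Any given function in $L^1(m)$ is $dA$-integrable on such sectors, for almost every leaf.
\end{lemma}

\begin{proof}
Let $Q$ be a rational rectangle and $Q_0\subset Q$ a rational rectangle sharing a full side with $Q$. Cover $Q$ by $l$ thin rectangles perpendicular to this side, with overlap at most two. By \eqref{eq:defect}, the number of these over which a plaque on $Q_0$ fails to continue has $\lambda_{Q_0}$-integral at most $C\sigma(\bar Q)$. Let $l\to\infty$ and apply Fatou's lemma. Almost every plaque on $Q_0$ then continues to $Q$ minus finitely many slits, which are perpendicular to the given side and end on the opposite one. Continuation preserves the measure, so a function in $L^1(m)$ is integrable on almost every such slit rectangle.

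Now $\Delta$ contains a small angular sector with vertex $a$ around a horizontal or vertical ray. Choose $Q\ni a$ and $Q_0$ inside this sector, across the ray. We obtain a continuation of $\zeta$ to a small disc around $a$, slit along the opposite ray. It contains angular sectors around the two perpendicular rays, and we can repeat the argument as often as we wish.
\end{proof}

If $\zeta$ does not extend as a plaque near $a$, we say that the leaf has a \emph{branch point} over $a$. Its \emph{order} $e$ is the least positive integer such that $\zeta(a+e^w)$ has period $2\pi ie$, or $\infty$ if there is none. Each leaf has countably many branch points.

If $e<\infty$, then $\zeta$ is a holomorphic function of $\tau=(t-a)^{1/e}$ on a punctured disc. It has finite area because $|b|^2\in L^1(m)$, so it extends across $\tau=0$. In particular $e\geq2$.

\begin{lemma}\label{lem:finite}
On almost every leaf, near a branch point of finite order $e$ we have
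\[
|\Psi|\leq\big(1-\tfrac1e\big)\log|t-a|^{-2}+O(1).
\]
\end{lemma}

\begin{proof}
Use \eqref{eq:siegel} on the punctured $\tau$-disc, which is mapped into one chart. The map $Z$ is bounded, so it extends, and $\|Z(0)\|<1$ by the maximum principle. Since $\rho$ is bounded, so is the holomorphic function $1/\det\alpha$. Hence $\rho$ is comparable to $|\tau|^{2l}$ for an \emph{integer} $l\geq0$.

On the other hand $e^{-\Psi}\in L^1(m)$. By Lemma \ref{lem:sector}, $|\tau|^{2e-2-2l}$ is integrable near $\tau=0$. Therefore $l\leq e-1$.
\end{proof}

\subsection{The branching measure}
Recall that $d$ is the radius of the largest centered disc in $D$ over which a germ extends. It is $1$-Lipschitz along the leaves. Cover a compact set $E\subset D$ by squares of side $r$ and apply \eqref{eq:defect} to the tripled squares. This gives
\begin{equation}\label{eq:quad}
m\big((E\times X)\cap\{d<r\}\big)\leq C_Er^2 .
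\end{equation}

If $d<{\rm dist}(t,\partial D)$, there is a branch point at distance $d$. It is unique wherever $d$ is differentiable. A \emph{ray} is a maximal straight path $\mathfrak r:(0,\ell)\to{\rm leaf}$ issuing from a branch point, parametrized by length, such that $d(\mathfrak r(r))=r$. Almost every point with $d<{\rm dist}(t,\partial D)$ lies on exactly one ray.

For $0<c<1$, the map $\mathfrak r(r)\mapsto\mathfrak r(cr)$ multiplies $m$ by $c^2$, by \S\ref{ss:transverse}. So if $A$ is a set of rays of length greater than $r$, the number
\[
\varkappa(A)=r^{-2}\,m\{\mathfrak r(r'):\mathfrak r\in A,\ r'<r\}
\]
does not depend on $r$. This defines a measure $\varkappa$ on rays, and we have polar coordinates:
\begin{equation}\label{eq:polar}
\int_{\{d<{\rm dist}(t,\partial D)\}}F\,dm=\iint_0^{\ell}F(\mathfrak r(r))\,2r\,dr\,d\varkappa .
\end{equation}
Let $a$ and $e$ denote the position and the order of the origin of a ray. By \eqref{eq:quad}, $a_*\varkappa$ is a Radon measure on $D$. By \eqref{eq:polar}, the limit in Theorem \ref{thm:main} exists and equals
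\[
\cB=a_*\big((1-\tfrac1e)\,\varkappa\big).
\]

\subsection{Integration along the leaves}\label{ss:stokes}
Let $W$ be a vector field tangent to the leaves, locally Lipschitz along them, and supported over a compact subset of $D$. Assume that $W$ and its divergence in the coordinate $t$ belong to $L^1(m)$. If $W$ vanishes on $\{d<r\}$ for some $r>0$, then
\begin{equation}\label{eq:stokes}
\int{\rm div}\,W\,dm=0 .
\end{equation}
Indeed, a partition of unity in $t$ of mesh less than $r/4$ reduces this to the divergence theorem on plaques over a square.

For small fixed $r_0$ and $r<r_0$, put $\Lambda=\log(r_0/r)$ and
\[
\eta_r=\min\big(1,\Lambda^{-1}\log^+(d/r)\big).
\]
As $r\to0$ we have $\eta_r\to1$, and $\nabla\eta_r\to0$ in $L^2_{\rm loc}(m)$ by \eqref{eq:polar}. Therefore \eqref{eq:stokes} also holds without the vanishing assumption if $W\in L^2(m)$.

In particular \eqref{eq:ibp} holds for all bounded $\phi$ which are locally Lipschitz along the leaves, are supported over a compact subset of $D$, and satisfy $V\phi\in L^2(m)$. We now replace $\cF$ by the closure of these functions. Section \ref{sec:jensen} applies without change, because it only used \eqref{eq:ibp} and the chain and truncation rules.

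The new space contains the functions $\chi(t){\bf 1}_\cP(\zeta)$, where $\chi\in C_c^\infty(\Delta)$ and $\cP$ is any Borel set of plaques over $\Delta$. So the resolvent equation now holds on almost every plaque. In Proposition \ref{prop:jensen} we have $\Xi_s+\psi=G_s^q(h\psi)$ and $q=0$ on $K$. Truncating $h\psi$ and passing to the limit in $L^1(K,m)$, we obtain from \eqref{eq:BB}
\begin{equation}\label{eq:super}
(1-sL)\,\Xi_s=s\,|\dbar b|^2\qquad\text{on almost every plaque in }K^\circ .
\end{equation}

\section{The second variation formula}\label{sec:formula}

It remains to prove \eqref{eq:main}. By \eqref{eq:sigma}, it is the conjunction of Propositions \ref{prop:lower} and \ref{prop:upper} below.

\subsection{The lower bound}
We first treat the model problem which arises by blowing up a branch point. Write $w=w_1+iw_2$.

\begin{lemma}\label{lem:model}
Let $e\in\{2,3,\dots,\infty\}$ and $0<\epsilon<1/2$. Let $F$ be an entire function with $|F(0)|=1$, such that $F(2\pi il)=0$ for $0<|l|<e$, and such that $|F|$ has period $2\pi ie$ if $e<\infty$. Assume that
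\begin{equation}\label{eq:L2}
\int_{|w_2|<\pi e}|F|^2\,\frac{e^{2w_1}}{(1+e^{2w_1})^{1+\epsilon}}\,dw_1dw_2<\infty .
\end{equation}
Let $S$ be a supersolution of $\partial_w\partial_{\bar w}S=e^{2w_1}S$ on $\bC$ with $0\leq S\leq2\gamma_1(e^w)$, and assume that
\[
S\geq\min\big(\log|F|^2-C,\,2\gamma_1(e^w)\big)\quad\text{on }\{w_1<0\}.
\]
Then $S\geq(1-\frac1e-\epsilon)\,\gamma_1(e^w)$.
\end{lemma}

\begin{proof}
Suppose first that $e<\infty$. By periodicity and \eqref{eq:L2}, $F=\sum c_\alpha e^{\alpha w}$, where $\alpha$ runs through the points of a coset of $\frac1e\bZ$ in $(-1,\epsilon)$. The values of $F$ on $2\pi i\bZ$ force each of the $e$ classes of exponents modulo $\bZ$ to occur. So some exponent is less than $\epsilon-1+1/e$.

If $e=\infty$, the Paley-Wiener theorem and \eqref{eq:L2} give $F=\int_{-1}^\epsilon c(\alpha)e^{\alpha w}d\alpha$ with $c\in L^2$. The values on $2\pi i\bZ$ show that the periodization of $c$ is the constant $F(0)$. So $c=F(0)$ on $(\epsilon-1,0)$.

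In both cases, a bound $|F|^2\leq Ce^{A|w_1|}$ on the left half-plane forces
\begin{equation}\label{eq:type}
A\geq2\big(1-\tfrac1e-\epsilon\big).
\end{equation}

By \eqref{eq:L2} and the submean inequality, such a bound does hold with $A=2$. Since $\gamma_1(e^w)=2|w_1|+O(1)$ on the left half-plane, we get $S\geq\log^+|F|^2-C$ there. On this half-plane the function $S-2\gamma_1(e^w)+4|w_1|$ is superharmonic and differs from $S$ by a bounded amount. Hence there is a harmonic function $H$ with
\[
\log^+|F|^2\leq H\leq S+C .
\]

By the Herglotz representation there is $A_0\geq0$ such that $H\geq A_0|w_1|$, and $H/|w_1|\to A_0$ along the negative real axis. The Phragm\'en-Lindel\"of principle in the two quadrants gives $|F|^2\leq Ce^{A|w_1|}$ for every $A>A_0$. Thus $A_0$ satisfies \eqref{eq:type}, and $S\geq A_0|w_1|-C$.

Let $0<c<A_0/2$. The supersolution $S-c\,\gamma_1(e^w)$ is bounded below and is non-negative for $w_1\ll0$. Its negative part tends to $0$ as $w_1\to+\infty$, uniformly in $w_2$. By the minimum principle it is non-negative.
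\end{proof}

\begin{prop}\label{prop:lower}
We have $\sigma\geq t_*(|\dbar b|^2m)+\cB$.
\end{prop}

\begin{proof}
Fix a closed rectangle $Q$, a number $\delta>0$ and a covering as in \eqref{eq:cover}. Let $\Xi^i_s,\varepsilon^i_s$ be the functions of Proposition \ref{prop:jensen} for $K_i$, extended by zero, and let $\Xi_s,\varepsilon_s$ be their sums. Then
\begin{equation}\label{eq:total}
\frac1s\int\Xi_s\,dm\leq\sigma(Q)+\delta .
\end{equation}
We let $s\to0$ along a sequence such that $\sum_s\varepsilon_s/s\in L^1(m)$.

\medskip
{\bf Step 1: away from the branch points.} Consider a small disc in a plaque contained in some $K_i^\circ$. By \eqref{eq:super} and $\Xi^i_s\geq0$, the function $\Xi^i_s/s$ dominates the solution of $(1-sL)v=|\dbar b|^2$ with zero boundary values. Hence
\begin{equation}\label{eq:step1}
\liminf_{s\to0}\Xi_s/s\geq|\dbar b|^2\qquad m\text{-almost everywhere on }Q\times X.
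\end{equation}

\medskip
{\bf Step 2: near a branch point.} We claim that at every branch point over $a\in Q^\circ$ of almost every leaf, in the coordinate $t=a+\sqrt s\,e^w$,
\begin{equation}\label{eq:step2}
\liminf_{s\to0}\Xi_s(w)\geq\big(1-\tfrac1e\big)\gamma_1(e^w)\qquad\text{for all }w\in\bC .
\end{equation}
To prove this we may pass to subsequences freely.

By Lemma \ref{lem:sector}, the coordinate $w$ is defined on any given compact subset of $\bC$ when $s$ is small. By the integrability statement in that lemma, $\varepsilon_s\to0$ in $L^1_{\rm loc}(\bC)$, and the area of $\zeta$ on compact sets tends to $0$. Holomorphic maps of small area have small derivative, so the images of compact sets shrink to points. We can thus assume that there are squares $\Sigma_s$ exhausting $\bC$ which are mapped into one set $K_i^\circ$.

By \eqref{eq:schwarz}, $\partial_w\partial_{\bar w}\psi\to0$ locally uniformly. After shrinking the $\Sigma_s$, we can write $\psi=\log|E_s|^2+o(1)$ uniformly on $\Sigma_s$, with $E_s$ holomorphic.

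By \eqref{eq:super}, the functions $\min(\Xi_s^i,2\gamma_1(e^w))$ are supersolutions of the equation in Lemma \ref{lem:model}. We may assume that they converge in $L^1_{\rm loc}$ to a supersolution $S$. Then $\liminf\Xi_s\geq S$ pointwise. It is enough to construct, for each $\epsilon$, a function $F$ as in that lemma.

Fix $s$. Choose $w_s$ with $|w_s|<s$ such that the points of the leaf with coordinates $w_s+2\pi il\in\Sigma_s$ are regular, and are distinct unless the indices agree modulo $e$. We also ask that $\psi$ agree there with its smooth representative. Almost every $w_s$ will do. Let $(t_0,z_0)$ be the point with coordinate $w_s$. Extend $e_{z_0}$ to a function $f_k$ by Lemma \ref{lem:ext}, with
\[
\gamma(t)=\epsilon s^\epsilon(s+|t|^2)^{-1-\epsilon}.
\]

On $\Sigma_s$ we have $\f=2\re\vartheta$ with $\vartheta$ holomorphic. The functions $F_{s,k}=k^{-n/2}f_ke^{-k\vartheta}$ are holomorphic on $\Sigma_s$, and
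\[
|F_{s,k}|^2=\rho_k\,|\langle f_k,e_{\zeta}\rangle_t|^2 .
\]
They are bounded in $L^2$, so a subsequence converges as $k\to\infty$ to some $F_s$. By Lemma \ref{lem:orth}, the vectors $e_\zeta$ belonging to different sheets are asymptotically orthogonal over $t_0$ and over almost every $t$. Hence $|F_s|^2=\rho$ at $w_s$, and $F_s$ vanishes at the points $w_s+2\pi il$ with $0<|l|<e$. Bessel's inequality and Fatou's lemma give
\[
\int_{\Sigma_s\cap\{|w_2|<\pi e\}}\frac{|F_s|^2}{\rho}\,\gamma(t-t_0)\,dA\leq1 .
\]
If $e<\infty$, then $|F_s|$ has period $2\pi ie$.

Let now $x$ be a point of $\Sigma_s$ with $w_1<0$ at which Proposition \ref{prop:jensen} holds. Then $|t(x)-t_0|\leq4\sqrt s$. By the Cauchy-Schwarz inequality and scaling,
\[
\Big(\int\|f_k\|_t\,\gamma_s(t-t(x))\,dA\Big)^2\leq\int\frac{\gamma_s(t-t(x))^2}{\gamma(t-t_0)}\,dA\leq C_\epsilon .
\]
Insert this in \eqref{eq:J2} and \eqref{eq:J1}, drop the term $\log c_k\leq0$, and let $k\to\infty$. We obtain
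\[
\log\big(|F_s|^2/\rho\big)\leq\Xi^i_s+2\varepsilon^i_s+\log C_\epsilon\qquad\text{almost everywhere on }\Sigma_s\cap\{w_1<0\}.
\]
A subsequence of $F_s/E_s$ converges as $s\to0$ to an entire function $F$, which satisfies all the hypotheses of Lemma \ref{lem:model}. Letting $\epsilon\to0$ proves \eqref{eq:step2}.

\medskip
{\bf Step 3.} Split the integral in \eqref{eq:total} along $\{d=r_0\}$. On $\{d<r_0\}$ use \eqref{eq:polar} and the substitution $r=\sqrt s\,r'$. Since $\int_0^\infty\gamma_1(r')\,2r'dr'=1$, Fatou's lemma with \eqref{eq:step1} and \eqref{eq:step2} gives
\[
\sigma(Q)+\delta\geq\int_{(Q\times X)\cap\{d>r_0\}}|\dbar b|^2\,dm+\cB(Q^\circ).
\]
Let $r_0$ and $\delta$ tend to $0$. As $Q$ is arbitrary, the proposition follows.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
We have $\sigma\leq t_*(|\dbar b|^2m)+\cB$. If $\Psi$ is bounded, then $\cB=0$.
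\end{prop}

\begin{proof}
Let $\chi\geq0$ be a test function on $D$. On the leaves, $L\Psi=|\dbar b|^2+\Ric(\omega)(b,\bar b)$. This function is locally $m$-integrable by Proposition \ref{prop:lower}. By the definition of $\sigma$,
\[
I:=\int\chi\,d\sigma-\int\chi\,|\dbar b|^2dm=\int(\Psi\,L\chi-\chi\,L\Psi)\,dm .
\]
Interior estimates on plaques show that $\nabla\Psi$ is locally integrable on $\{d>r\}$. We can therefore apply \eqref{eq:stokes} to $\eta_r(\Psi\nabla\chi-\chi\nabla\Psi)$. As $L$ is one quarter of the Laplacian,
\[
I=\lim_{r\to0}\frac14\int\nabla\eta_r\cdot\big(\nabla(\chi\Psi)-2\Psi\nabla\chi\big)\,dm .
\]

We have $|\nabla\eta_r|\leq1/(\Lambda d)$. Now $1/d\in L^{3/2}_{\rm loc}(m)$ by \eqref{eq:quad}, and $\Psi\in L^3(m)$. So the second term tends to $0$. We compute the first one along the rays, using \eqref{eq:polar} and $\chi\Psi\leq0$:
\[
\frac14\int\nabla\eta_r\cdot\nabla(\chi\Psi)\,dm=\frac1{2\Lambda}\int_{\{\ell>r\}}\Big[\chi\Psi\circ\mathfrak r\Big]_r^{\min(\ell,r_0)}d\varkappa\leq\frac1{2\Lambda}\int_{\{\ell>r\}}\chi|\Psi|(\mathfrak r(r))\,d\varkappa .
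\]
If $\Psi$ is bounded, this tends to $0$. Then $I\leq0$, and $\cB=0$ by Proposition \ref{prop:lower}.

In general $e^{|\Psi|}\in L^1(m)$. By \eqref{eq:polar} there is a sequence $r\to0$ along which $\int_{\{\ell>r\}}r^2e^{|\Psi|(\mathfrak r(r))}d\varkappa\leq1$. Along this sequence, $(|\Psi|-\log r^{-2})^+$ has bounded $\varkappa$-integral, and its contribution disappears after division by $\Lambda$. The remaining integrand $\min(|\Psi|,\log r^{-2})/2\Lambda$ is bounded. Its upper limit is at most $1-1/e$: this is Lemma \ref{lem:finite} if $e<\infty$, and is clear if $e=\infty$. Fatou's lemma gives $I\leq\int\chi\,d\cB$.
\end{proof}

This proves \eqref{eq:main}. For a geodesic we have $b=-\frac12\nabla^{1,0}\dot u_t$, $dd^c\cM=\frac14\cM''\,dA$, and $\pi\,dA$ is Lebesgue measure. This gives \eqref{eq:maingeo} and completes the proof of Theorem \ref{thm:main}.

\section{Applications to geodesics}\label{sec:appl}

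In this section $D$ is the strip $\{0<\re t<1\}$. If $\mathfrak b=0$, then $\varkappa=0$ because $1-1/e\geq1/2$. In that case $d={\rm dist}(t,\partial D)$ on almost every leaf. By the monodromy theorem, almost every leaf is then a plaque over the whole strip.

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) A lower bound on $\omega_{u_t}^n$ gives $\mathfrak b=0$ by Proposition \ref{prop:upper}. Assume now that $\mathfrak b=0$. The Poincar\'e density of the strip is $\pi/(2\sin(\pi\re t))$, so the estimate follows from \eqref{eq:BB}, \eqref{eq:schwarz} and \eqref{eq:main}.

Take the base point in \eqref{eq:siegel} over a given $t_0$. Then $\|Z\|\leq1/2$ on a neighborhood of $t_0$ which does not depend on the leaf. The Taylor coefficients of $L\psi$ in $(t-t_0,\overline{t-t_0})$ therefore satisfy uniform Cauchy estimates, and the average of $L\psi$ is real analytic.

(2) By \S\ref{ss:transverse}, almost every leaf contains a plaque over a disc whose real parts lie in the given interval. The function $|\dbar b|^2$ vanishes on this plaque. It is real analytic on the leaf, so it vanishes on the whole leaf.

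(3) By \eqref{eq:maingeo}, $\mathfrak b=0$ and $\dbar b=0$ almost everywhere in the approximate sense. We first show that the geodesic is non-degenerate. On the leaves, $LU=-\omega(b,\bar b)$ and $L\Psi=\Ric(\omega)(b,\bar b)$. So $F=(-\Psi-CU-C')^+$ is subharmonic on them for large $C$, and $\int_XF\,d\mu_t$ is a convex function of real $t$.

For large $C'$ we have $F\leq(\Psi_t-\Psi_i)^-$ for $i=0,1$, where $\Psi_t=\Psi(t,\cdot)$. The K-energy is continuous on $[0,1]$ \cite{BB17}, so the relative entropy of $\mu_t$ with respect to $\mu_i$ tends to $0$ as $t\to i$. By Pinsker's inequality,
\[
\int(\Psi_t-\Psi_i)^-d\mu_t\leq\|\mu_t-\mu_i\|\to0 .
\]
Hence $F=0$. Thus $\omega_{u_t}\geq c\,\omega$, and $b$ is bounded.

In a chart, the function $\f(t,z+y)+\f(t,z-y)-2\f(t,z)$ is $O(|y|^2)$. Its image under $L$ is at least $c\,|b(t,z+y)-b(t,z)|^2$. Integrating against a cut-off, we find that $b(t,\cdot)\in W^{1,2}$ for almost every $t$. Its weak and approximate derivatives agree, so it is a holomorphic vector field.

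The space of these fields is finite dimensional. So $b(t,\cdot)$ is determined by the equations $b(t,\zeta_i(t))=\zeta_i'(t)$ for finitely many plaques, and it depends meromorphically on $t$. It is independent of $\im t$, hence constant. The leaves are the orbits of this field, and its flow carries $\omega_{u_t}$ to $\omega_{u_{t'}}$ because the Jacobi fields preserve $\im g$.
\end{proof}

\begin{example}\label{ex}
Let $X$ be a curve of genus at least two, and let $f:X\to\mathbb P^1$ be holomorphic of degree $N$ with critical values in $\bC^*$. The form $\Theta=N^{-1}dd^c\log(1+|e^tf|^2)$, extended smoothly across the poles, defines a smooth solution of \eqref{eq:hcma} independent of $\im t$. Its leaves lie in the curves $\{e^tf={\rm const}\}$. We have $\dbar b=0$ almost everywhere, and
\[
\frac{d^2}{dt^2}\cM(u_t)=4\pi\mathfrak b=\frac1N\sum_p\frac{d^2}{dt^2}\log\big(1+e^{2t}|f(p)|^2\big),
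\]
where $p$ runs through the critical points of $f$, counted with multiplicity. Here all the convexity comes from branching.

The forms $\omega_{u_0}$ and $\omega_{u_1}$ vanish at the critical points, but $(1-\delta)u_0$ and $(1-\delta)u_1$ belong to $\cH$. The geodesic joining them also has $\mathfrak b\neq0$ for small $\delta>0$. Suppose otherwise, along a sequence $\delta\to0$. These geodesics converge uniformly to $(u_t)$, and holomorphic maps from the strip to $X$ form a normal family. Since $\mu_{1/2}$ has full support, we obtain in the limit a plaque $\zeta$ of $\Theta$ through $(1/2,p)$. Then $e^tf(\zeta(t))$ is a non-zero constant, which contradicts $df(p)=0$.
\end{example}

\begin{thebibliography}{RWN15}

\bibitem[BeBu79]{BeBu79} E. Bedford and D. Burns, \emph{Holomorphic mapping of annuli in $\bC^n$ and the associated extremal function}, Ann. Scuola Norm. Sup. Pisa \textbf{6} (1979), 381--414.

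\bibitem[BK77]{BK77} E. Bedford and M. Kalka, \emph{Foliations and complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. \textbf{30} (1977), 543--571.

\bibitem[BLS93]{BLS93} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\bC^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. \textbf{112} (1993), 77--125.

\bibitem[BT76]{BT76} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. \textbf{37} (1976), 1--44.

\bibitem[Ber19]{Ber19} R. J. Berman, \emph{On the strict convexity of the K-energy}, Pure Appl. Math. Q. \textbf{15} (2019).

\bibitem[BB17]{BB17} R. J. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. \textbf{30} (2017), 1165--1196.

\bibitem[BDL17]{BDL17} R. J. Berman, T. Darvas and C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. \textbf{21} (2017), 2945--2988.

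\bibitem[Bern06]{Bern06} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier \textbf{56} (2006), 1633--1662.

\bibitem[BL16]{BL16} B. Berndtsson and L. Lempert, \emph{A proof of the Ohsawa-Takegoshi theorem with sharp estimates}, J. Math. Soc. Japan \textbf{68} (2016), 1461--1472.

\bibitem[Che00]{Chen00} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. \textbf{56} (2000), 189--234.

\bibitem[CLP16]{CLP16} X. X. Chen, L. Li and M. P\u aun, \emph{Approximation of weak geodesics and subharmonicity of Mabuchi energy}, Ann. Fac. Sci. Toulouse Math. \textbf{25} (2016), 935--957.

\bibitem[CT08]{CT08} X. X. Chen and G. Tian, \emph{Geometry of K\"ahler metrics and foliations by holomorphic discs}, Publ. Math. IH\'ES \textbf{107} (2008), 1--107.

\bibitem[CTW17]{CTW17} J. Chu, V. Tosatti and B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE \textbf{3} (2017), Paper No. 15.

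\bibitem[Dar15]{Dar15} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. \textbf{285} (2015), 182--219.

\bibitem[DL12]{DL12} T. Darvas and L. Lempert, \emph{Weak geodesics in the space of K\"ahler metrics}, Math. Res. Lett. \textbf{19} (2012), 1127--1135.

\bibitem[dT04]{dT04} H. de Th\'elin, \emph{Sur la laminarit\'e de certains courants}, Ann. Sci. \'Ecole Norm. Sup. \textbf{37} (2004), 304--311.

\bibitem[DNL21]{DNL21} E. Di Nezza and C. H. Lu, \emph{Geodesic distance and Monge-Amp\`ere measures on contact sets}, arXiv preprint, December 2021.

\bibitem[Don02]{Don02} S. K. Donaldson, \emph{Holomorphic discs and the complex Monge-Amp\`ere equation}, J. Symplectic Geom. \textbf{1} (2002), 171--196.

\bibitem[Duj10]{Duj10} R. Dujardin, \emph{Wermer examples and currents}, Geom. Funct. Anal. \textbf{20} (2010), 398--415.

\bibitem[FO87]{FO87} M. Fukushima and M. Okada, \emph{On Dirichlet forms for plurisubharmonic functions}, Acta Math. \textbf{159} (1987), 171--213.

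\bibitem[GS26]{GS26} W. Guo and Z. Sheng, \emph{Branched covers and fiberwise degeneration along weak K\"ahler geodesics}, arXiv:2611.07451.

\bibitem[H\'el91]{Hel91} F. H\'elein, \emph{R\'egularit\'e des applications faiblement harmoniques entre une surface et une vari\'et\'e riemannienne}, C. R. Acad. Sci. Paris \textbf{312} (1991), 591--596.

\bibitem[LV13]{LV13} L. Lempert and L. Vivas, \emph{Geodesics in the space of K\"ahler metrics}, Duke Math. J. \textbf{162} (2013), 1369--1381.

\bibitem[Mab87]{Mab87} T. Mabuchi, \emph{Some symplectic geometry on compact K\"ahler manifolds. I}, Osaka J. Math. \textbf{24} (1987), 227--252.

\bibitem[RWN15]{RWN15} J. Ross and D. Witt Nystr\"om, \emph{Harmonic discs of solutions to the complex homogeneous Monge-Amp\`ere equation}, Publ. Math. IH\'ES \textbf{122} (2015), 315--335.

\bibitem[Sem92]{Sem92} S. Semmes, \emph{Complex Monge-Amp\`ere and symplectic manifolds}, Amer. J. Math. \textbf{114} (1992), 495--550.

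\bibitem[XY26]{XY26} X. Xiao and Q. Yao, \emph{Spatial degeneracy along weak geodesics in the space of K\"ahler potentials}, arXiv:2611.00744.

\bibitem[YY26]{YY26} Y. Yang and Z. You, \emph{Foliations and laminar currents for $C^2$ maximal plurisubharmonic functions}, arXiv:2610.28262.

\end{thebibliography}

\end{document}
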